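\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\BP}{\mathrm{BP}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\fail}{fail}

\title{Matching Belief Propagation Robustly in Sparse Planted Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the accuracy of belief propagation can be achieved in polynomial time when an adversary controls a small constant fraction of the nodes. This holds for every sparse planted factor model with finitely many labels and positive weights, including general stochastic block models, hypergraph block models and noisy planted constraint satisfaction problems. We assume nothing about the signal-to-noise ratio or the number of fixed points. The algorithm outputs a list of constant size, and for symmetric models, such as the $k$-community block model, a single labelling. This answers a question of Liu and Moitra at constant average degree, where the answer was known for two symmetric communities. The proof uses no bound on the spectrum of a random graph. It rests on a semidefinite program whose rounded solutions lie near a set of very small entropy, which lets us generate fresh side information from corrupted data.
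\end{abstract}

\section{Introduction}

In the stochastic block model (SBM) \cite{HLL83}, each of $n$ nodes has a hidden label, and two nodes are joined with a probability that depends on their labels. In the symmetric version the labels are uniform in $[k]$ and the edge probability is $\frac dn(1-\lambda+k\lambda\one\{\text{same label}\})$, where $-\frac1{k-1}<\lambda<1$. When the average degree $d$ is constant, some labels cannot be recovered, and one asks for the largest fraction that can.

Decelle, Krzakala, Moore and Zdeborov\'a \cite{DKMZ11} predicted that belief propagation (BP) achieves the best accuracy of any efficient algorithm. The same prediction is made for hypergraphs, planted constraint satisfaction and other sparse inference problems \cite{RSZ19,LMR21}. For the symmetric SBM, efficient algorithms beat random guessing above the Kesten--Stigum threshold $d\lambda^2=1$ \cite{Mas14,MNS18,BLM15,AS18}. The sharp accuracy has been obtained in regimes where one can prove a uniqueness theorem for the informative fixed point of BP. These are two communities \cite{MNS16,YP22}, and more communities far enough above the threshold \cite{CS21,GP23}.

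Liu and Moitra \cite{LM22} asked how much accuracy survives if an adversary rewires all the edges at $\eps n$ nodes. For two communities they achieved error $O(\eps)+e^{-(1+o(1))C/2}$, where $C$ is the signal-to-noise ratio, and they proved an analogous bound for $k$ communities. The exponent is optimal as $C\to\infty$. They also raised a broader question: can a provably robust algorithm match the \emph{sharp} accuracy of BP, and can it do so beyond the block model?

\subsection{Our Results}

We answer both parts affirmatively for sparse models. In a \emph{planted factor model}, tuples of nodes are observed at rates that depend on their labels in an arbitrary way. Our benchmark is BP run on uncorrupted data and helped by the true labels of a vanishing fraction of the nodes.

\begin{theorem}[Informal, see Theorem~\ref{thm:main}]
Fix a sparse planted factor model with finitely many labels and positive weights, and fix $\gamma>0$. There is $\eps>0$ and a polynomial-time algorithm that tolerates $\eps n$ corrupted nodes and outputs a constant number of labellings, one of which has accuracy at least that of BP minus $\gamma$.
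\end{theorem}

At a density where the accuracy of BP jumps, the theorem gives the limit from below. This is the natural target, since the adversary can lower the density. A list is needed because a model may have symmetries. In the most studied case it can be dropped.

\begin{theorem}[Informal, see Theorem~\ref{thm:sym} and Corollary~\ref{cor:opt}]
In the symmetric SBM with any $k$, $d$ and $\lambda$, the algorithm can output one labelling with this accuracy, up to renaming the communities. If $d\lambda^2>1+56\max(\lambda,1/k)\log k$, or if $k=2$ and $d\lambda^2>1$, its accuracy is within $\gamma$ of the information-theoretic optimum.
\end{theorem}

The closest earlier result is that of Hopkins, Hua, Mohanty, Rajaraman and Steurer \cite{HHMRS26}, who settled the case of two symmetric communities. They robustly recover the second eigenvector of the nonbacktracking matrix and start BP from it, using the spectral theory of \cite{BLM15} and the uniqueness theorem of \cite{YP22}. A general model can have several informative fixed points \cite{RSZ19}, and some of its structure may become detectable only after other structure has been estimated. A single eigenvector computation then need not suffice.

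Other robust algorithms for the SBM achieve either weak recovery above the Kesten--Stigum threshold \cite{DdNS21,DdHS23,MRW24} or the optimal error exponent at large signal-to-noise ratio \cite{LM22,DHLSS25}. For planted constraint satisfaction and non-uniform hypergraphs, the algorithms that reach the threshold \cite{LMR21,FSZ26} give weak recovery on uncorrupted inputs. Our theorem gives robust weak recovery in these models as a special case (Corollary~\ref{cor:ks}).

\subsection{Scope of the Guarantees}

Unlike Liu and Moitra, we take the average degree to be constant, and our $\eps$ depends on the model and on $\gamma$. The proof uses compactness and gives no explicit bound on $\eps$. The algorithm knows the model and solves a constant number of linear and semidefinite programs, whereas the algorithm of \cite{HHMRS26} runs in nearly linear time.

Liu and Moitra also allow unboundedly many monotone changes. Our theorem cannot be extended to that adversary, who can make weak recovery impossible at parameters where BP succeeds \cite{MPW16}.

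\subsection{Broader Context}

We use several ideas from earlier work. Holding out edges to gain independence appears in \cite{MNS16,HS17,AS18}. Walks of constant length are used for robustness in \cite{BMR21,DdNS21,MRW24}. The diffuse functions of Section~\ref{sec:tree} generalize the Kesten--Stigum martingale \cite{KS66}, which \cite{HHMRS26} identify with the nonbacktracking eigenvector. Lemma~\ref{lem:stable} is related to results of \cite{JM04,GP23} on weak side information below the threshold, but it concerns a fixed point that may be informative. Our rounding by clipped Gaussians follows \cite{CW04}. For graphs, the reduction from node to edge corruptions is in \cite{DdHS23}. For dense spiked matrices, Ivkov and Schramm \cite{IS26} make approximate message passing robust to corruption of a principal minor.

\section{Problem Setup}

\begin{definition}[Planted Factor Model]
A model $\M$ consists of a distribution $\pi$ on $[k]$ with full support and finitely many \emph{types} $a$. Each type has an arity $r_a\ge1$ and a weight $\psi_a:[k]^{r_a}\to(0,\infty)$. In a sample $(\sigma,G)$, the labels $\sigma_1,\dots,\sigma_n$ are drawn independently from $\pi$. Then, independently for each type $a$ and ordered tuple $e\in[n]^{r_a}$, the instance $G$ receives $\mathrm{Poisson}(\psi_a(\sigma_e)/n^{r_a-1})$ \emph{factors} of type $a$ on $e$.
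\end{definition}

Factors of arity one are called \emph{hints}. We write $\M_s$ for the model with all weights multiplied by $s$. For a pair $w=(w^+,w^-)$ of positive functions on $[k]$, the model $\M+w$ has two additional types of hint, with weights $w^+$ and $w^-$.

\begin{definition}[$\eps$-Corruption]
An instance $G'$ is an $\eps$-corruption of $G$ if there is a set of at most $\eps n$ nodes such that $G$ and $G'$ have the same factors among those avoiding this set.
\end{definition}

Inserting or deleting $\eps n$ factors is a special case. An SBM with edge probabilities $2\psi(\sigma_i,\sigma_j)/n$ becomes a model with one binary type once its edges are oriented at random. The Bernoulli and Poisson versions can be coupled to differ in $O(1)$ edges in expectation, and we count these as corruptions.

Fix a finite set of answers and a \emph{score} $S(x,\hat x)\in[0,1]$ for answering $\hat x$ when the label is $x$. The \emph{accuracy} of a vector of answers $\hat\sigma$ is $\frac1n\sum_iS(\sigma_i,\hat\sigma_i)$. The standard score is $\one\{x=\hat x\}$.

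\begin{definition}
The model $\M$ \emph{robustly attains} $\alpha$ if there are constants $\eps>0$ and $K$, and a randomized polynomial-time algorithm with $K$ outputs, such that $\E\fail(\sigma,G)\to0$ as $n\to\infty$. Here $\fail(\sigma,G)$ is the supremum, over all $\eps$-corruptions $G'$ of $G$, of the probability that on input $G'$ every output has accuracy below $\alpha$.
\end{definition}

Equivalently, the algorithm succeeds with probability $1-o(1)$ against every adversary who sees $(\sigma,G)$.

We call $\M$ \emph{symmetric} if $\pi$ is uniform and every weight of arity at least two is invariant under permutations of $[k]$. Its hints are unrestricted. Such a model robustly attains $\alpha$ \emph{up to relabelling} if the definition holds with $K=1$ and the standard score, with accuracy maximized over permutations of $[k]$.

\section{Which Accuracy Should We Aim For?}

The neighborhood of a node is described by a random labelled tree. The root $o$ has label $\sigma_o\sim\pi$. Consider a node with label $x$. For each type $a$, position $j\le r_a$ and $y\in[k]^{r_a}$ with $y_j=x$, the node occupies position $j$ in
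\[
\mathrm{Poisson}\Big(\psi_a(y)\prod_{p\ne j}\pi(y_p)\Big)
\]
new factors of type $a$. The other positions $p$ of each such factor hold new children with labels $y_p$. Let $T$ be the whole tree, with types and positions but without labels.

\begin{definition}[Accuracy of BP]
Reveal the label of each node of the tree independently with probability $\delta\ge0$. Define
\begin{gather*}
\BP_\delta(\M)=\E\max_{\hat x}\E\big[S(\sigma_o,\hat x)\mid T,\text{ revealed labels}\big],\\
\BP(\M)=\lim_{\delta\downarrow0}\BP_\delta(\M),\qquad
\BP^-(\M)=\lim_{s\uparrow1}\BP(\M_s).
\end{gather*}
\end{definition}

The quantity $\BP_\delta$ is the limiting accuracy of BP on an uncorrupted instance with a $\delta$-fraction of labels revealed, as in \cite{KMS16}. No algorithm of bounded radius does better with the same information. The revealed labels push BP off its unstable fixed points, so $\BP$ can be much larger than $\BP_0$. All of these quantities are nondecreasing when weights are scaled up or hints are added, because an observer can discard factors. Hence the limits exist, and $\BP^-(\M_s)=\BP(\M_s)$ for all but countably many $s$.

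\begin{theorem}[General Models]\label{thm:main}
For every score, every model $\M$ robustly attains every $\alpha<\BP^-(\M)$.
\end{theorem}

\begin{theorem}[Symmetric Models]\label{thm:sym}
Every symmetric model $\M$ robustly attains every $\alpha<\BP^-(\M)$ up to relabelling.
\end{theorem}

\begin{remark}
For $s$ close to $1$, the adversary can turn a sample of $\M$ into a sample of $\M_s$. An efficient robust algorithm that exceeded $\BP^-(\M)$ would therefore beat BP on uncorrupted samples of $\M_s$, contrary to the prediction discussed in the introduction.

The adversary can likewise replace each weight $\psi_a$ by $(1-\eta)\psi_a+\eta$ for small $\eta$. If some weights vanish, as in planted coloring, the algorithm can make this change itself by deleting and inserting random factors. The theorems then apply to the slightly noisy model.
\end{remark}

For the symmetric SBM, the following known result makes the optimality unconditional in a wide range.

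\begin{theorem}[\cite{MNS16,YP22,GP23}]\label{thm:unique}
Suppose that $k=2$ and $d\lambda^2>1$, or that $d\lambda^2>1+56\max(\lambda,1/k)\log k$. Then the BP recursion of the symmetric SBM, started from any informative permutation-symmetric observation of the labels, has the same limit as when started from the true labels. The accuracy $\mathrm{OPT}$ of this limit bounds the limiting expected accuracy of every estimator.
\end{theorem}

\begin{corollary}\label{cor:opt}
Under the assumptions of Theorem~\ref{thm:unique}, the symmetric SBM robustly attains every $\alpha<\mathrm{OPT}$ up to relabelling.
\end{corollary}

\section{Technical Overview}

BP of constant depth is robust on a sparse instance, because few nodes are near a corruption. So it would be enough to supply BP with independent hints. A natural source is a small held-out set of edges. We compute a vector $u$ that correlates with the labels, and tell each node the values of $u$ at its held-out neighbors. As \cite{HHMRS26} point out, this fails with an arbitrary robust weak recovery algorithm. The adversary has seen the held-out edges and can make $u$ depend on them.

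\paragraph{Low Entropy} We restore independence by restricting where $u$ can lie. Take two communities with labels $\pm1$ and $d\lambda^2>1$. Let $M$ be the matrix with entry $(d\lambda)^{-L}$ for each pair of nodes at distance $L$. For every constant $L$, the vector $M\sigma$ has entries of constant typical size and constant correlation with $\sigma$. However, $\|M\|_F^2\approx(d\lambda^2)^{-L}n$. So at any fixed precision, the set $\{My:|y|^2=O(n)\}$ has a net of size $e^{\theta n}$, where $\theta\to0$ as $L\to\infty$. Corruptions change few rows of $M$, and after clipping they barely move this set.

We can therefore take a union bound over everything the adversary could make us choose. One use of this is to test candidates $u$ on held-out edges. The test is a quadratic form, and we maximize it by semidefinite programming.

\paragraph{Fresh Hints} A second use is to analyze the hints. For a fixed $u$ they are exactly independent. An algorithm that is robust and usually succeeds must in fact succeed on all but an exponentially small fraction of hint sets, by concentration of measure. It therefore succeeds for all $u$ in the net at once. This reduces robust inference in one model to robust inference in a model with more hints.

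\paragraph{General Models} Group together the labels that the current hints do not distinguish. We prove a dichotomy on the tree. Either the fixed point that BP reaches without revealed labels is stable, and a few revealed labels would not help, or there is an analogue of $M\sigma$ whose hints split one of the groups. The second case can occur at most $k-1$ times. We never need to know what the fixed points are.

\subsection{Paper Organization}

Section~\ref{sec:prelims} collects basic tools. Section~\ref{sec:tree} proves the dichotomy. Section~\ref{sec:sdp} finds the vector $u$, and Section~\ref{sec:boost} turns it into hints and proves the main theorems. Two elementary proofs are deferred to the appendix.

\section{Notation and Preliminaries}\label{sec:prelims}

We write $|\cdot|$ for the Euclidean norm. On $\R^n$ we also use $\langle u,u'\rangle=\frac1n\sum_iu_iu_i'$ and $\|u\|^2=\langle u,u\rangle$. On $\R^k$, orthogonality refers to $\langle\phi,g\rangle_\pi=\sum_x\pi(x)\phi(x)g(x)$. The map $\clip_R$ projects each coordinate onto $[-R,R]$. From now on $C$ denotes a constant that depends only on the model, and in Sections~\ref{sec:sdp} and~\ref{sec:boost} also on the data fixed at the start of Section~\ref{sec:sdp}. We write w.h.p.\ for probability $1-o(1)$. A term $o_\eps(1)$ tends to zero with $\eps$ when all other constants are fixed.

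We use three standard facts \cite{McD89,Ver18}.
\begin{itemize}
\item \emph{Bounded differences.} If a function of $m$ independent variables changes by at most $b$ when one variable changes, then it deviates from its mean by $\beta$ or more with probability at most $2e^{-2\beta^2/(mb^2)}$.
\item \emph{Blowing up.} If a set has probability at least $1/2$ under a product measure on $n$ coordinates, then a random point is at Hamming distance more than $\beta n$ from it with probability at most $2e^{-\beta^2n/2}$.
\item \emph{Sudakov's inequality.} The set $\{My:|y|\le\ell\}$ can be covered by $\exp(O(\ell^2\|M\|_F^2/\beta^2))$ Euclidean balls of radius $\beta$.
\end{itemize}

\begin{definition}[Blocks]
Two labels are in the same \emph{block} of $\M$ if every hint weight takes the same value on both. Let $V\subseteq\R^k$ be the space of functions that are constant on blocks.
\end{definition}

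\begin{claim}\label{claim:unbiased}
For every $g\in V$ and $\eta>0$, there is a bounded function of the hints at a node of $\M_\eta$ whose mean is $g(x)$ when the node has label $x$.
\end{claim}
\begin{proof}
The hint counts follow a product of Poisson laws, and different blocks give different laws. These laws are linearly independent, since their generating functions are distinct exponentials. They remain so when restricted to some finite set of count vectors. Hence a function supported on that set can have any prescribed mean on each block.
\end{proof}

\subsection{Local Computations Are Robust}

The depth-$L$ neighborhood of a node consists of the factors that touch nodes at distance less than $L$ from it, together with their nodes. We use \emph{local convergence} in the following form. If a function of the labelled depth-$L$ neighborhood is bounded by a polynomial in its size, then its average over the $n$ nodes converges in probability to its mean on the tree. This standard fact follows from Chebyshev's inequality: the neighborhoods of two fixed nodes couple w.h.p.\ with two independent trees, and their sizes have bounded moments of all orders. Applying it to the squared size and using Cauchy--Schwarz, w.h.p.
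\begin{equation}\label{eq:small}
\sum_{i\in U}(\text{size of the depth-$L$ neighborhood of }i)\le C_L\sqrt{|U|n}\qquad\text{for all }U\subseteq[n].
\end{equation}

\begin{lemma}[Cleaning]\label{lem:clean}
There is a polynomial-time procedure that, w.h.p.\ over $G$, turns every $\eps$-corruption of $G$ into an instance that differs from $G$ in at most $C\eps^{1/3}n$ factors. For each fixed $L$, all but $o_\eps(1)n$ nodes then have the same depth-$L$ neighborhood as in $G$.
\end{lemma}
\begin{proof}See Appendix~\ref{app}.\end{proof}

\begin{corollary}\label{cor:base}
Every model $\M$ robustly attains every $\alpha<\BP_0(\M)$, with $K=1$.
\end{corollary}
\begin{proof}
Clean the input. At each node whose depth-$L$ neighborhood is a tree, give the Bayes-optimal answer for that tree. By martingale convergence, the accuracy of this rule on the tree exceeds $\alpha$ for large $L$. Now apply local convergence and Lemma~\ref{lem:clean}.
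\end{proof}

\subsection{Birkhoff's Coefficient}

For a $k\times k$ matrix $P$ with positive entries, let
\[
\Delta(P)=\max_{x,x',y,y'}\log\frac{P(x,y)P(x',y')}{P(x,y')P(x',y)},\qquad\tau(P)=\tanh\frac{\Delta(P)}4 .
\]
The coefficient $\tau$ is unchanged by transposition and by positive rescaling of rows or columns. Birkhoff's theorem \cite{Bir57} gives $\tau(PP')\le\tau(P)\tau(P')$.

\begin{claim}\label{claim:birkhoff}
\emph{(a)} If $P$ is the law of $(X,Y)$, then $|\Cov(\phi(X),g(Y))|\le4\tau(P)|\phi|_\infty|g|_\infty$.

\emph{(b)} If moreover all entries of $P$ are at least $\beta$, then
$\tau(P)\le\beta^{-2}\max_{x,y}|\Cov(\one_{X=x},\one_{Y=y})|$.

\emph{(c)} If $P$ is any positive matrix with $P(x,y)\le\kappa P(x,y')$ for all $x,y,y'$, then for probability vectors $m$ and $m'$,
\[
\left|\frac{Pm}{|Pm|_1}-\frac{Pm'}{|Pm'|_1}\right|_1\le4\kappa\,\tau(P)\,|m-m'|_1 .
\]
\end{claim}
\begin{proof}See Appendix~\ref{app}.\end{proof}

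\section{Key Properties of the Tree}\label{sec:tree}

Let $|v|$ be the depth of a node $v$ and let $T_v$ be the unlabelled subtree below it. The \emph{message} $m_v$ is the posterior law of the root label of a tree that is observed to be $T_v$. Let $d(x)$ be the expected number of factors directly below a node with label $x$. By Bayes' rule, the law of the labels of depth at most $L$ given $T$ is proportional to
\begin{equation}\label{eq:gibbs}
\prod_{|v|<L}\pi(x_v)e^{-d(x_v)}\ \prod_e\psi_e(x_e)\ \prod_{|v|=L}m_v(x_v).
\end{equation}
Here $e$ ranges over the factors of the depth-$L$ neighborhood and $\psi_e$ is the weight of the type of $e$.

Let $\tau(u,v)$ be the Birkhoff coefficient of the law of $(\sigma_u,\sigma_v)$ given $T$, and set $\tau(v,v)=1$. Two properties follow from \eqref{eq:gibbs}.
\begin{itemize}
\item If the node $v$ lies on the path from $u$ to $u'$, then $\tau(u,u')\le\tau(u,v)\tau(v,u')$, by the Markov property.
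\item If $v$ is below $u$, then $\tau(u,v)$ depends only on the branch of $T_u$ that contains $v$, and it does not depend on $T_v$. The rest of $T$ only rescales rows and columns.
\end{itemize}
Define
\[
\chi_L=\E\sum_{|v|=L}\tau(o,v)^2,\qquad\Lambda(\M)=\lim_{L\to\infty}\chi_L^{1/L}.
\]
Conditioning on the root label increases a nonnegative expectation by a factor of at most $1/\min\pi$. So the two properties give $\chi_{L+L'}\le\chi_L\chi_{L'}/\min\pi$, and the limit exists. In the symmetric SBM, $\Lambda=d\lambda^2$.

\subsection{The Stable Case}

\begin{lemma}\label{lem:stable}
If $\Lambda(\M)\le1$, then $\BP(\M_s)\le\BP_0(\M)$ for every $s<1$.
\end{lemma}
\begin{proof}
In the tree of $\M$, mark each factor independently with probability $s$. The root's component in the marked factors is a tree of $\M_s$. Reveal each label in this component with probability $\delta$. Let $m^{(j)}$ be the law of $\sigma_o$ given $T$, the marks and the revealed labels of depth less than $jL$, where $L$ is chosen below. Put $\iota_j=\E|m^{(j)}-m_o|^2$, so $\iota_0=0$.

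Let $v_1,\dots,v_N$ be the nodes of depth $L$ in the marked component. To pass from $m_o$ to $m^{(j+1)}$, we first disclose the revealed labels in the subtrees of $v_1,\dots,v_N$, one subtree at a time. Step $i$ replaces $m_{v_i}$ in \eqref{eq:gibbs} by its updated version $m^{(j)}_{v_i}$. Just before and just after this step, the root posterior is proportional to $P_i$ times the message at $v_i$. The positive matrix $P_i$ is determined by the first $L$ levels and the current messages at the other nodes of depth $L$. Only one weight $\psi_e$ in \eqref{eq:gibbs} involves $v_i$, so Claim~\ref{claim:birkhoff}(c) applies with $\kappa=\max\psi/\min\psi$.

Given the first $L$ levels with their labels and marks, $P_i$ is independent of the subtree at $v_i$, and the mean of $|m^{(j)}_{v_i}-m_{v_i}|^2$ is at most $\iota_j/\min\pi$. Finally we disclose the revealed labels of depth less than $L$, which changes the posterior with probability $O_L(\delta)$. The increments of the posterior are orthogonal, so
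\begin{equation}\label{eq:recursion}
\iota_{j+1}\le C\,\iota_j\,\E\sum_{i\le N}\tau(P_i)^2+C_L\delta,
\end{equation}
where $C$ does not depend on $L$.

If no message were replaced, the expectation in \eqref{eq:recursion} would be $s^L\chi_L$. Since $s\Lambda<1$, we can fix $L$ with $Cs^L\chi_L\le1/4$. For each outcome of the first $L$ levels, $\tau(P_i)$ is a uniformly continuous function of the messages at depth $L$. Each of these messages moves by at most $\iota_j/\min\pi$ in conditional mean square. Also $\tau\le1$ and $\E N<\infty$. Hence there is $\iota_*>0$, independent of $j$ and $\delta$, such that $\iota_j\le\iota_*$ implies $\iota_{j+1}\le\iota_j/2+C_L\delta$.

For small $\delta$, induction gives $\iota_j\le2C_L\delta$ for all $j$. Letting $j\to\infty$, an observer of $T$, the marks and all revealed labels has accuracy at most $\BP_0(\M)+O_L(\sqrt\delta)$. This observer can achieve $\BP_\delta(\M_s)$, and the lemma follows as $\delta\to0$.
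\end{proof}

\subsection{The Unstable Case}

When $\Lambda>1$, a weighted vote of distant labels predicts something about the root that $T$ does not.

\begin{lemma}\label{lem:vote}
Suppose $\Lambda(\M)>1$. There are $\phi\in\R^k$, $g\in V\cup V^\perp$, a constant $c_0>0$ and an infinite set of depths $L$ for which
\[
F_L=\frac1{\chi_L}\sum_{|v|=L}c_v\big(g(\sigma_v)-\E[g(\sigma_v)\mid T]\big),\qquad c_v=\Cov(\phi(\sigma_o),g(\sigma_v)\mid T),
\]
satisfies $\E F_L^2\le C$ and $\E[F_L\phi(\sigma_o)]\ge c_0$. Moreover $\E\sum_v(c_v/\chi_L)^2\le C/\chi_L\to0$.
\end{lemma}
\begin{proof}
Fix $b\in(\sqrt\Lambda,\Lambda)$. Since $\chi_L/b^L\to\infty$, infinitely many $L$ satisfy
\begin{equation}\label{eq:record}
\chi_{L-\ell}\le b^{-\ell}\chi_L\qquad\text{for all }0\le\ell\le L.
\end{equation}
We consider only these $L$. We take $\phi$ and $g$ from a fixed basis of $\R^k$ contained in $V\cup V^\perp$. Claim~\ref{claim:birkhoff}(a) gives $|c_v|\le C\tau(o,v)$, which proves the last assertion.

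For distinct $v,v'$ of depth $L$, let $v_0$ be their last common ancestor, and let $u\neq u'$ be the children of $v_0$ leading to them. Then
\[
|c_vc_{v'}\Cov(g(\sigma_v),g(\sigma_{v'})\mid T)|\le C\tau(o,v)\tau(o,v')\tau(v,v')\le C\tau(o,v_0)^2\tau(u,v)^2\tau(u',v')^2 .
\]
Given $\sigma_{v_0}$, the coefficient $\tau(o,v_0)$ is independent of the subtree at $v_0$. Given the children of $v_0$ and their labels, the subtrees at $u$ and $u'$ are independent. The expected number of pairs $(u,u')$ is bounded. Summing over $\ell=|v_0|$, adding the terms with $v=v'$, and using \eqref{eq:record},
\[
\E F_L^2\le\frac C{\chi_L^2}\Big(\chi_L+\sum_{\ell<L}\chi_\ell\,\chi_{L-\ell-1}^2\Big)\le C+C\sum_{\ell\ge0}\chi_\ell\,b^{-2\ell}.
\]
The series converges because $b^2>\Lambda$.

Next, $\E[F_L\phi(\sigma_o)]=\E\sum_vc_v^2/\chi_L$. Call $v$ \emph{bare} if there is no factor below $v$ and the root lies in only one factor. The coefficient $\tau(o,v)$ depends neither on $T_v$ nor on the other branches at the root, and factors arrive as Poisson processes. Hence
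\[
\E\sum_{|v|=L}\tau(o,v)^2\one\{v\text{ bare}\}\ge e^{-2\max_xd(x)}\chi_L .
\]
For bare $v$, each of $x_o$ and $x_v$ enters only one weight $\psi_e$ in \eqref{eq:gibbs}, and $m_v\propto\pi e^{-d}$. So all entries of the law of $(\sigma_o,\sigma_v)$ given $T$ are at least $1/C$. By Claim~\ref{claim:birkhoff}(b), $\tau(o,v)^2$ is at most $C$ times the sum of $c_v^2$ over all pairs $(\phi,g)$ from the basis. One pair therefore has $\E\sum_vc_v^2\ge c_0\chi_L$ for infinitely many of our depths.
\end{proof}

\begin{corollary}\label{cor:gain}
In the setting of Lemma~\ref{lem:vote}, suppose an observer sees $T$ and variables $\hat g_v$ that are uniformly bounded and, given the labelled tree, independent with means $g(\sigma_v)$. Then the observer's posterior $m'$ for $\sigma_o$ satisfies
\[
\E\Big(\sum_x\phi(x)(m'(x)-m_o(x))\Big)^2\ge c_1,
\]
where $c_1>0$ does not depend on the bound on the $\hat g_v$.
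\end{corollary}
\begin{proof}
Replace $g(\sigma_v)$ by $\hat g_v$ in $F_L$ to obtain an observable variable $\hat F_L$. It satisfies $\E[\hat F_L\mid T]=0$, and $\E(\hat F_L-F_L)^2\to0$ by the last assertion of the lemma. Also
\[
c_0\le\E[\hat F_L\phi(\sigma_o)]=\E\Big[\hat F_L\sum_x\phi(x)(m'(x)-m_o(x))\Big].
\]
Apply Cauchy--Schwarz and let $L\to\infty$.
\end{proof}

\subsection{Instability Splits a Block}

The algorithm will use only the following property of these votes.

\begin{definition}[Diffuse Functions]\label{def:diffuse}
A square-integrable function $f$ of the labelled tree is \emph{diffuse} if for every $\delta>0$ there are a depth $L$, a number $h$ and functions $g_v\in\R^k$ for $|v|\le L$, with $h$ and the $g_v$ determined by $T$, such that
\[
\E\Big(f-h-\sum_vg_v(\sigma_v)\Big)^2\le\delta\qquad\text{and}\qquad\E\sum_v|g_v|^2\le\delta .
\]
For any integrable $f$ we write $\bar f(x)=\E[f\mid\sigma_o=x]$.
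\end{definition}

We may always take $h$ and the $g_v$ to be \emph{local}, meaning that they are determined by an unlabelled neighborhood of fixed depth and vanish for all but finitely many such neighborhoods. Indeed, start with error $\delta/2$ and set the coefficients to zero when the first $L$ levels are very large. Then take conditional expectations given many more levels, and restrict to finitely many neighborhoods. By dominated and martingale convergence each step adds arbitrarily little error, and no step increases $\E\sum_v|g_v|^2$.

\begin{definition}[Pair Kernels]
Choose a type $a$, positions $j\ne l$, and a block $B_p$ for each other position $p$. The associated \emph{pair kernel} is the operator on $\R^k$ given by
\[
(Q\zeta)(x)=\sum_{y:\,y_j=x}\psi_a(y)\,\zeta(y_l)\prod_{p\ne j,l}\one_{B_p}(y_p)\prod_{p\ne j}\pi(y_p).
\]
Its adjoint $Q^*$ with respect to $\pi$ is the pair kernel with $j$ and $l$ exchanged.
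\end{definition}

Let $I(t)=\E|m_o|^2$ in the model $\M_t$. This is a nondecreasing function of $t$.

\begin{lemma}\label{lem:split}
Suppose that $I$ is continuous at $t$ and $\Lambda(\M_t)>1$. Then there are a diffuse function $f$ for $\M_t$, a pair kernel $Q$ and a block $B$ such that $Q(\one_B\bar f)\notin V$.
\end{lemma}
\begin{proof}
The models $\M$ and $\M_t$ have the same blocks, and the same pair kernels up to scaling. If some $Q\one_B\notin V$, take $f=1$. So assume that every pair kernel preserves $V$. By taking adjoints, every pair kernel also preserves $V^\perp$. Apply Lemma~\ref{lem:vote} to $\M_t$.

Suppose that $g\in V$. For any $t'>t$, an observer of the tree of $\M_{t'}$ can thin it to a tree of $\M_t$. By Claim~\ref{claim:unbiased}, the discarded hints provide variables $\hat g_v$ as in Corollary~\ref{cor:gain}. Thus $I(t')-I(t)\ge c_1/|\phi|^2$ for all $t'>t$, which contradicts continuity. Hence $g\in V^\perp$.

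Let $f$ be a weak limit in $L^2$ of a subsequence of the $F_L$. By Mazur's lemma, $f$ is a norm limit of convex combinations of $F_L$'s with all depths as large as we like. By the last assertion of Lemma~\ref{lem:vote} and convexity, $f$ is diffuse. Also $\langle\phi,\bar f\rangle_\pi\ge c_0$, so $\bar f\ne0$.

Let $Z$ be the span of the functions $\one_B\cdot Q\zeta$, over all blocks $B$, pair kernels $Q$ and $\zeta\in V^\perp$. Then $Z\subseteq V^\perp$, and $Z$ is closed under multiplication by $V$. We claim that $\bar f\in Z$.

For a factor $e$ with its parent at position $j$ and messages $m_p$ from its children, define
\[
\mu_e(x)=\sum_{y:\,y_j=x}\psi_e(y)\prod_{p\neq j}m_p(y_p).
\]
If each $m_p/\pi\in V$, then $\mu_e$ is a hint weight or a linear combination of functions $Q\one_B$, so $\mu_e\in V$. In the same way $d(\cdot)\in V$. Since $m_v\propto\pi e^{-d}\prod_e\mu_e$, induction on the observed depth and martingale convergence show that $m_v/\pi\in V$ almost surely.

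Now let $v'$ be the child at position $l$ of a factor $e$ below $v$. Then
\[
\E[\zeta(\sigma_{v'})\mid T,\sigma_v=x]=\frac1{\mu_e(x)}\sum_{y:\,y_j=x}\psi_e(y)\zeta(y_l)\prod_{p\ne j}m_p(y_p).
\]
This is $1/\mu_e\in V$ times a linear combination of functions $Q(\one_B\zeta)$, so it lies in $Z$ whenever $\zeta\in V^\perp$. Iterating along the path from $v$ to $o$, the function $\zeta_v(x)=\E[g(\sigma_v)\mid T,\sigma_o=x]$ lies in $Z$ for every $v\neq o$. In particular $\E[g(\sigma_v)\mid T]=\langle m_o/\pi,\zeta_v\rangle_\pi=0$. Therefore
\[
\bar F_L=\frac1{\chi_L}\,\E\sum_{|v|=L}c_v\,\frac{m_o}\pi\,\zeta_v\in Z,
\]
and $\bar f\in Z$ as claimed.

A nonzero element of $Z$ is not orthogonal to all the generators of $Z$. So for some $B$, $Q$ and $\zeta\in V^\perp$ we have $0\ne\langle\bar f,\one_BQ\zeta\rangle_\pi=\langle Q^*(\one_B\bar f),\zeta\rangle_\pi$. Thus $Q^*(\one_B\bar f)\notin V$.
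\end{proof}

\section{The Initialization SDP}\label{sec:sdp}

Fix $t<1$, a diffuse function $f$ for $\M_t$, a pair kernel $Q$ of $\M$ and a block $B$ with $Q(\one_B\bar f)\notin V$. Scale $f$ so that $\E f^2\le1/2$. Let $Q$ be defined by the type $a$, the positions $j,l$ and the blocks $B_p$, and set $B_l=B$. Put
\[
\eta=\frac{1-t}4,\qquad q(w)=\min_{g\in V}\langle w-g,w-g\rangle_\pi,\qquad c=q\big(\eta\,Q(\one_B\bar f)\big)>0.
\]

The algorithm cleans its input by Lemma~\ref{lem:clean}. It then sends each factor independently to one of five parts, with probabilities $t,\eta,\eta,\eta,\eta$. In the analysis we split $G$ as well, using the same coins for shared factors. This gives $G_0,H_0,H_1,H_2,H_3$, which are independent given $\sigma$. The instance $G_0$ follows $\M_t$ and the others follow $\M_\eta$. We define all objects from these clean parts. The symbols $N'$, $M'$, $J'$ and $G_0'$ denote the versions that the algorithm computes from its own parts.

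\subsection{A Quadratic Test}

By Claim~\ref{claim:unbiased}, the hints in $H_0$ give a bounded estimate $\xi_i^{A}$ with mean $\one_{A}(\sigma_i)$, for each node $i$ and block $A$. For a tuple $e\in[n]^{r_a}$ let $\omega(e)=\prod_{p\ne j}\xi^{B_p}_{e_p}$, and let $\bar\omega$ be a constant bound on $|\omega|$. For $u\in\R^n$ define $w_u\in\R^k$ by
\[
w_u(x)=\frac\eta{n^{r_a-1}}\sum_{(e_p)_{p\ne j}}\psi_a\big(x,(\sigma_{e_p})_{p\ne j}\big)\,\omega(e)\,u_{e_l},
\]
where $x$ is placed at position $j$. Then $|w_u|_\infty\le C\|u\|$. If $u_i$ is a bounded function $f_1$ of the labelled depth-$L$ neighborhood of $i$ in $G_0$, then grouping the sum by labels and using local convergence gives
\begin{equation}\label{eq:wlimit}
w_u\to\eta\,Q(\one_B\bar f_1)\qquad\text{in probability.}
\end{equation}

We want a vector $u$ with $q(w_u)$ bounded below, and we estimate this quantity from $H_1$ and $H_2$. Among the type-$a$ factors of $H_1$, discard those whose node $e_j$ is at position $j$ in more than $D$ of them. Among the rest, discard those whose node $e_l$ is at position $l$ in more than $D$. Let $(Y_1u)_i$ be the sum of $\omega(e)u_{e_l}$ over the surviving factors with $e_j=i$. Define $Y_2$ from $H_2$ in the same way, and set
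\[
N(u)=\langle Y_1u,Y_2u\rangle-\sum_{\text{blocks }A}\frac{\langle Y_1u,\xi^A\rangle\langle Y_2u,\xi^A\rangle}{\pi(A)} .
\]

\begin{lemma}\label{lem:test}
There are constants $D$ and $\Gamma$ with the following properties.

\emph{(a)} For all $u,z$, we have $|N(u)-N(z)|\le\Gamma\|u-z\|(\|u\|+\|z\|)$. The same holds for $N'$.

\emph{(b)} For every $R$ there is $\theta>0$ such that w.h.p.\ $(\sigma,H_0)$ has the following property. For each fixed $u\in[-R,R]^n$, with probability at least $1-2e^{-\theta n}$ over $H_1$ and $H_2$,
\[
|N(u)-q(w_u)|\le0.05c\|u\|^2+0.01c .
\]

\emph{(c)} For every $R$, w.h.p.\ $|N'(u)-N(u)|=o_\eps(1)$ uniformly over $u\in[-R,R]^n$.
\end{lemma}
\begin{proof}
On any input, the rows and columns of $Y_1$ and $Y_2$ have $\ell_1$ norm at most $\bar\omega D$. This bounds their operator norms and gives (a) with $\Gamma=CD^2$.

For (b), condition on $(\sigma,H_0)$. A factor is discarded only if at least $D$ other factors share its node $e_j$ or at least $D$ share its node $e_l$. These counts are Poisson with bounded means, so the event has probability at most some $\beta_D$, with $\beta_D\to0$ as $D\to\infty$. Hence $|\E(Y_1u)_i-w_u(\sigma_i)|\le C\beta_D\|u\|$ for all $i$, and likewise for $Y_2$. By the law of large numbers, w.h.p.\ every $w\in\R^k$ satisfies
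\[
\|w(\sigma)\|^2-\sum_A\frac{\langle w(\sigma),\xi^A\rangle^2}{\pi(A)}=q(w)+o(1)|w|^2,
\]
where $w(\sigma)=(w(\sigma_i))_i$. Since $Y_1$ and $Y_2$ are independent, $|\E N(u)-q(w_u)|\le(C\beta_D+o(1))\|u\|^2$. We fix $D$ so that this is at most $0.05c\|u\|^2$.

Group the type-$a$ factors of $H_1$, and those of $H_2$, by their node $e_j$. This gives $2n$ independent variables. Changing one of them affects at most $2D$ columns, and so at most $4D^2$ surviving factors. The entries of $Y_1u$ and $Y_2u$ are at most $\bar\omega DR$ in size, so $N(u)$ changes by at most $CD^3R^2/n$. The bounded differences inequality proves (b).

For (c), the $i$-th entries of $Y_1u$, $Y_2u$ and $\xi^A$ are bounded, and they are determined by $u$ and a neighborhood of $i$ of bounded depth. Apply Lemma~\ref{lem:clean}.
\end{proof}

\subsection{The Program and Its Rounding}

We choose three more constants, in this order.
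\begin{itemize}
\item Take $\gamma\le0.1$ so that $5\Gamma\gamma\le0.1c$, and so that $\E(f_1-f)^2\le\gamma^2$ implies $q(\eta Q(\one_B\bar f_1))\ge0.97c$.
\item Take $R_0\ge1$ with $\E(f-\clip_{R_0}f)^2\le\gamma^2/16$.
\item Take $R\ge R_0$ with $\E(X-\clip_RX)^2\le\gamma^2$ for a centered Gaussian $X$ of variance $R_0^2$.
\end{itemize}
The argument depends on fixing these \emph{before} the parameter $\delta$ of Definition~\ref{def:diffuse}.

Given $\delta$, take local $h$ and $g_v$ for $f$, and write $f_\delta=h+\sum_vg_v(\sigma_v)$. Let $M$ be the following $n\times(1+kn)$ matrix. Its $i$-th row is computed from the neighborhood of $i$ in $G_0$. It has $h/\sqrt n$ in the first column and $g_v(x)$ in column $(v,x)$. The vector $y^*=(\sqrt n,(\one\{\sigma_v=x\})_{v,x})$ has $|y^*|^2=2n$, and $(My^*)_i$ is the value of $f_\delta$ at $i$. By local convergence, w.h.p.
\begin{equation}\label{eq:frob}
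\|M\|_F^2\le2\delta n .
\end{equation}

\begin{definition}[Initialization SDP]
Among centered jointly Gaussian vectors $(y,z)\in\R^{1+kn}\times\R^n$, maximize $\E N'(z)$ subject to
\[
\E|y|^2\le2n,\qquad\E\|z\|^2\le1,\qquad\E\|z-M'y\|^2\le\gamma^2,\qquad\E z_i^2\le R_0^2\quad\forall i .
\]
This is a semidefinite program in the covariance matrix of $(y,z)$.
\end{definition}

\noindent\textbf{Algorithm 1} (\textsc{Compute Seed}). Solve the SDP to additive error $0.05c$. Draw up to $n$ independent samples $y$ from the solution. Output $u=\clip_R(M'y)$ for the first sample with
\[
\Phi(y):=N'(u)-0.1c\|u\|^2-0.05c\,|y|^2/n\ \ge\ 0.3c .
\]

\begin{lemma}\label{lem:seed}
For all sufficiently small $\rho>0$ and all $\theta_0>0$, there is a choice of $\delta$ such that the following holds w.h.p.\ for all sufficiently small $\eps$. There is a set $\mathcal N\subseteq[-R,R]^n$, determined by the clean instance $G_0$, with $|\mathcal N|\le e^{\theta_0n}$. Algorithm 1 outputs a vector $u$, and some $\tilde u\in\mathcal N$ satisfies
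\[
\|u-\tilde u\|\le2\rho\qquad\text{and}\qquad q(w_{\tilde u})\ge0.2c .
\]
\end{lemma}
\begin{proof}
\emph{A good solution exists.} Assume $\sqrt\delta\le\gamma/4$ and let $z^*=\clip_{R_0}(My^*)$. The maps $x\mapsto\clip_{R_0}x$ and $x\mapsto x-\clip_{R_0}x$ are $1$-Lipschitz. So $\clip_{R_0}f_\delta$ is within $\gamma/2$ of both $f$ and $f_\delta$ in $L^2$. By local convergence and \eqref{eq:wlimit}, w.h.p.
\[
\|z^*\|\le1,\qquad\|z^*-My^*\|\le0.6\gamma,\qquad q(w_{z^*})\ge0.96c .
\]
The matrices $M$ and $M'$ differ in $o_\eps(1)n$ rows, and the entries of $My^*$ and $M'y^*$ are bounded in terms of $\delta$. So $\|z^*-M'y^*\|\le\gamma$ for small $\eps$. The vector $z^*$ is determined by $(\sigma,G_0)$, so Lemma~\ref{lem:test}(b,c) gives $N'(z^*)\ge0.85c$. Multiplying $(y^*,z^*)$ by a standard Gaussian scalar gives a feasible solution. Hence the computed solution has value at least $0.8c$.

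\emph{Rounding succeeds.} For a sample $(y,z)$ we have $\|u-z\|\le\|M'y-z\|+\|\clip_Rz-z\|$. Thus $\E\|u-z\|^2\le4\gamma^2$ and $\E\|u\|^2\le1.2^2$. By Lemma~\ref{lem:test}(a) and Cauchy--Schwarz, $\E N'(u)\ge0.8c-5\Gamma\gamma\ge0.7c$. Therefore $\E\Phi\ge0.4c$. Since $\Phi\le N'(u)\le\Gamma R^2$ always, each sample is accepted with probability at least $0.1c/(\Gamma R^2)$, and w.h.p.\ one is accepted. It satisfies
\begin{equation}\label{eq:accepted}
|y|^2\le20\Gamma R^2n/c\qquad\text{and}\qquad N'(u)\ge0.3c+0.1c\|u\|^2 .
\end{equation}

\emph{The output is near a small set.} By \eqref{eq:frob} and Sudakov's inequality, the set $\{My:|y|^2\le20\Gamma R^2n/c\}$ has a $\rho$-net in the norm $\|\cdot\|$ of size
\[
\exp\big(O(\Gamma R^2\delta n/(c\rho^2))\big).
\]
Choose $\delta$ so that this is at most $e^{\min(\theta_0,\theta/2)n}$, with $\theta$ from Lemma~\ref{lem:test}(b). Let $\mathcal N$ be the image of the net under $\clip_R$. The vectors $u$ and $\clip_R(My)$ differ in only $o_\eps(1)n$ coordinates. So for small $\eps$, some $\tilde u\in\mathcal N$ has $\|u-\tilde u\|\le2\rho$.

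By a union bound, w.h.p.\ the estimate in Lemma~\ref{lem:test}(b) holds on all of $\mathcal N$. Together with parts (a) and (c) and \eqref{eq:accepted}, it gives
\[
q(w_{\tilde u})\ge N(\tilde u)-0.05c\|\tilde u\|^2-0.01c\ge0.29c-4(\Gamma+c)R\rho-o_\eps(1)\ge0.2c.\qedhere
\]
\end{proof}

\section{Robust Boosting with Fresh Hints}\label{sec:boost}

\subsection{The Reduction}

We keep the setting of Section~\ref{sec:sdp}. Attach an independent uniform variable $U_e\in[0,1]$ to each type-$a$ factor $e$ of $H_3$. For $u\in[-R,R]^n$, define a set of hints $J(u)$ as follows. Each such factor places one hint at the node $e_j$. The hint has type $+$ if
\[
U_e\le\frac12+\frac{\omega(e)u_{e_l}}{4\bar\omega R},
\]
and type $-$ otherwise.

Condition on $(\sigma,G_0,H_0)$ and fix $u$. By Poisson thinning, the hint counts in $J(u)$ are independent Poisson variables. Their means at node $i$ are $W_u^\pm(\sigma_i)$, for a pair of functions $W_u=(W_u^+,W_u^-)$ with
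\[
\tfrac14\eta\min\psi_a\le W_u^\pm\le\eta\max\psi_a,\qquad W_u^+-W_u^-=\frac{w_u}{2\bar\omega R}.
\]
Let $\mathcal W$ be the compact set of all pairs $w$ that obey these upper and lower bounds and have $q(w^+-w^-)\ge0.2c/(2\bar\omega R)^2$. It does not depend on $\rho$, $\delta$ or $\eps$. For each $w\in\mathcal W$, the model $\M_t+w$ has more blocks than $\M$.

\begin{theorem}\label{thm:reduce}
If $\M_t+w$ robustly attains $\alpha$ for every $w\in\mathcal W$, then so does $\M$. If $\M$ is symmetric, the same implication holds up to relabelling.
\end{theorem}

By assumption, each $w\in\mathcal W$ has an algorithm with some tolerance $\eps_w>0$. The open balls of radius $\eps_w/20$ in the sup norm cover $\mathcal W$. Take a finite subcover, with centers $w^\nu$, tolerances $\eps_\nu$ and algorithms $\mathcal A_\nu$. Let $\eps_*=\min_\nu\eps_\nu$.

\medskip
\noindent\textbf{Algorithm 2} (\textsc{Boost}). Clean and split the input, and compute $u$ by Algorithm 1. Run every $\mathcal A_\nu$ on the instance $G_0'+J'(u)$, and return all of their outputs.

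\begin{proof}[Proof of Theorem~\ref{thm:reduce}]
We apply Lemma~\ref{lem:seed} with $\theta_0\le\eps_*^2/400$ and with $\rho$ small in terms of $\eps_*$.

\emph{Most hint sets are good.} Let $\fail_\nu$ be the failure function of $\mathcal A_\nu$. Choose $p_n\to0$ with $\E\fail_\nu\le p_n^2$ for every $\nu$. Call a hint set $J$ \emph{$\nu$-good} if $\fail_\nu(\sigma,G_0+J)\le p_n$. Apply Markov's inequality twice. It shows that w.h.p.\ $(\sigma,G_0)$ is such that, for each $\nu$, independent hints with weights $w^\nu$ are $\nu$-good with probability at least $1/2$. Condition on such $(\sigma,G_0)$ and on $H_0$. This fixes $\mathcal N$ and the pairs $W_{\tilde u}$.

\emph{All net points give nearly good hints.} Fix $\tilde u\in\mathcal N$ and $\nu$ with
\begin{equation}\label{eq:near}
|W_{\tilde u}-w^\nu|_\infty\le\eps_\nu/10 .
\end{equation}
We can couple $J(\tilde u)$ with hints of weights $w^\nu$ so that they differ at each node independently, with probability at most $\eps_\nu/5$. They then differ at more than $\eps_\nu n/4$ nodes with probability at most $e^{-\eps_\nu^2n/200}$. Combine this with the blowing-up inequality for $\beta=\eps_\nu/4$. Except with probability $3e^{-\eps_*^2n/200}$,
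\begin{equation}\label{eq:good}
J(\tilde u)\text{ differs from some $\nu$-good hint set at no more than $\eps_\nu n/2$ nodes.}
\end{equation}
Since $|\mathcal N|\le e^{\theta_0n}$, w.h.p.\ \eqref{eq:good} holds for all pairs $(\tilde u,\nu)$ that satisfy \eqref{eq:near}. This event does not involve the adversary.

\emph{The actual hints are close to these.} Let $u$ and $\tilde u$ be as in Lemma~\ref{lem:seed}. Then $W_{\tilde u}\in\mathcal W$, so \eqref{eq:near} holds for some $\nu$. By Lemma~\ref{lem:clean} and \eqref{eq:small}, only $o_\eps(1)n$ factors in the algorithm's copy of $H_3$ are missing, spurious or given a wrong value of $\omega$.

For the other factors we use the same variables $U_e$ in $J'(u)$ and $J(\tilde u)$. These variables play no part in determining $u$ or $\tilde u$. So the factors produce different hints independently, each with probability at most $|u_{e_l}-\tilde u_{e_l}|$. The squared degrees in $H_3$ sum to at most $Cn$ w.h.p., so by Cauchy--Schwarz these probabilities sum to at most $C\rho n$.

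Thus w.h.p.\ $G_0'+J'(u)$ differs from $G_0+J(\tilde u)$ in at most $(C\rho+o_\eps(1))n$ factors. This is at most $\eps_*n/2$ for small $\rho$ and $\eps$. By \eqref{eq:good}, the input to $\mathcal A_\nu$ is an $\eps_\nu$-corruption of $G_0+J$ for a $\nu$-good $J$. Hence $\mathcal A_\nu$ fails with probability at most $p_n$, which proves the first assertion.

\emph{Symmetric models.} Here we must select a single $\nu$. Let $\mathcal L_w$ be the law of the vector of all hint counts at a node of $\M_t+w$. It is a uniform mixture of $k$ products of Poisson laws. Distinct products are linearly independent, so $\mathcal L_w=\mathcal L_{\hat w}$ implies $w=\hat w\circ\varsigma$ for a permutation $\varsigma$ of $[k]$ that preserves each block of $\M$. By compactness there is $\beta>0$ such that, for $w,\hat w\in\mathcal W$,
\[
d_{\mathrm{TV}}(\mathcal L_w,\mathcal L_{\hat w})\le3\beta\quad\Longrightarrow\quad|w-\hat w\circ\varsigma|_\infty\le\eps_*/20\ \text{ for some such }\varsigma .
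\]
Fix a finite subset of $\mathcal W$ whose laws form a $\beta$-net of $\{\mathcal L_w:w\in\mathcal W\}$. The algorithm picks the member $\hat w$ whose law is closest to the empirical law of the hint counts in $G_0'+J'(u)$. It runs only one $\mathcal A_\nu$, chosen so that its ball contains $\hat w$.

W.h.p.\ the joint empirical law of the labels and the hint counts in $G_0$ is within $o(1)$ of its limit. Given this, fix $\tilde u\in\mathcal N$. Apply the bounded differences inequality to the frequencies of finitely many count vectors that carry almost all the mass. It shows that the empirical law for $G_0+J(\tilde u)$ is within $\beta/2$ of $\mathcal L_{W_{\tilde u}}$, except with probability $e^{-\theta_1n}$. Here $\theta_1>0$ does not depend on $\rho$ or $\delta$. Taking $\theta_0\le\theta_1/2$, this holds w.h.p.\ on all of $\mathcal N$. For small $\rho$ and $\eps$, passing to $G_0'+J'(u)$ moves the empirical law by at most $\beta/2$.

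It follows that $\mathcal L_{\hat w}$ is within $3\beta$ of $\mathcal L_{W_{\tilde u}}$. So \eqref{eq:near} holds with $w^\nu\circ\varsigma$ in place of $w^\nu$, for the selected $\nu$ and some $\varsigma$. By symmetry, applying $\varsigma$ to the labels of a sample of $\M_t+w^\nu\circ\varsigma$ gives a sample of $\M_t+w^\nu$. Up to relabelling, $\mathcal A_\nu$ therefore has the same guarantee in both models. The first part of the proof, applied with the finitely many centers $w^\nu\circ\varsigma$, shows that it succeeds.
\end{proof}

\subsection{Completing the Analysis}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:sym}]
We use downward induction on the number of blocks. Let $\alpha<\BP^-(\M)$ and choose $s<1$ with $\alpha<\BP(\M_s)$. Since $I$ is monotone, it is continuous at some $t\in(s,1)$.

If $\Lambda(\M_t)\le1$, then Lemma~\ref{lem:stable} applied to $\M_t$ gives
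\[
\alpha<\BP(\M_s)\le\BP_0(\M_t)\le\BP_0(\M),
\]
and Corollary~\ref{cor:base} finishes the proof.

If $\Lambda(\M_t)>1$, then Lemma~\ref{lem:split} provides $f$, $Q$ and $B$ as required in Section~\ref{sec:sdp}. In particular $V\ne\R^k$, so this case does not occur when there are $k$ blocks. For every $w\in\mathcal W$, the model $\M_t+w$ has more blocks than $\M$, and it is symmetric if $\M$ is. Moreover
\[
\BP^-(\M_t+w)\ge\BP\big((\M_t+w)_{s/t}\big)\ge\BP(\M_s)>\alpha .
\]
By induction each of these models robustly attains $\alpha$, up to relabelling in the symmetric case. Now apply Theorem~\ref{thm:reduce}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:opt}]
Consider the law of the root posterior in the definition of $\BP_\delta(\M_s)$. It is permutation-symmetric, and it is a fixed point of the BP recursion with average degree $sd$ and reveal probability $\delta$. It is monotone in $\delta$ and $s$ in the convex order, so it converges as $\delta\downarrow0$ and then $s\uparrow1$. The recursion is continuous because the weights are positive. So the limit is a symmetric fixed point at degree $d$ without revealed labels, and its accuracy is $\BP^-(\M)$.

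For $s$ close to $1$ we have $\Lambda(\M_s)=sd\lambda^2>1$. Corollary~\ref{cor:gain}, with $\hat g_v=g(\sigma_v)\one\{v\text{ revealed}\}/\delta$, shows that the limit is informative. Theorem~\ref{thm:unique} gives $\BP^-(\M)=\mathrm{OPT}$, and Theorem~\ref{thm:sym} applies.
\end{proof}

Finally, suppose that $m_o=\pi$ almost surely, so that BP has an uninformative fixed point. Then $\Lambda>1$ is the Kesten--Stigum condition that the squared correlations between the root and the nodes of depth $L$ have an exponentially growing expected sum.

\begin{corollary}\label{cor:ks}
Suppose that $m_o=\pi$ almost surely and $\Lambda(\M)>1$. Then there are $\eps>0$, a function $\phi$ with mean zero under $\pi$, and a polynomial-time algorithm with the following guarantee. Given an $\eps$-corrupted sample, it outputs a constant number of sets of nodes, and w.h.p.\ one of these sets $U$ has $\sum_{i\in U}\phi(\sigma_i)=\Omega(n)$.
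\end{corollary}
\begin{proof}
Considering roots with no factor or one factor shows that $d(\cdot)$ and all the functions $\mu_e$ are constant. So $\tau(o,v)$ depends only on the factors along the path from $o$ to $v$, and $\Lambda(\M_s)=s\Lambda(\M)>1$ for some $s<1$. Take $\phi$ from Lemma~\ref{lem:vote} for $\M_s$ and center it. Use the answers $\{0,1\}$ and the score $\hat x\,\phi(x)$, which an affine rescaling places in $[0,1]$. The variable $\sum_x\phi(x)m'(x)$, where $m'$ is the posterior with revealed labels, is bounded and has mean zero. By Corollary~\ref{cor:gain} its variance is bounded below uniformly in $\delta$. Hence so is the mean of its positive part, which is $\BP_\delta(\M_s)$ before rescaling. Apply Theorem~\ref{thm:main}.
\end{proof}

\appendix
\section{Deferred Proofs from Section~\ref{sec:prelims}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:clean}]
Let $r$ be the largest arity. W.h.p.\ $G$ has at most $Cn$ factors. Solve the linear program
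\[
\text{minimize }\sum_{e\in G'}\Big(1-\sum_pz_{e_p}\Big)_+\qquad\text{subject to }z\ge0,\quad\sum_iz_i\le\eps n .
\]
The indicator of the corrupted nodes shows that the optimum is at most $Cn$. Delete the factors at all nodes with $z_i\ge1/(2r)$. There are at most $2r\eps n$ such nodes. Each remaining factor contributes at least $1/2$ to the objective, so at most $2Cn$ remain. Next delete the factors at all nodes whose remaining degree exceeds $\eps^{-2/3}$. There are $O(\eps^{2/3}n)$ such nodes.

Every surviving spurious factor touches a corrupted node, so there are at most $\eps^{1/3}n$ of them. Every missing factor of $G$ touches one of $O(\eps^{2/3}n)$ corrupted or deleted nodes, so by \eqref{eq:small} there are $O(\eps^{1/3}n)$ of them.

Finally, the depth-$L$ neighborhood of a node changes only if the node is within distance $L$ in $G$ of a node of a changed factor. By \eqref{eq:small} there are $o_\eps(1)n$ such nodes.
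\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:birkhoff}]
Write $\tau=\tau(P)$, $X_1=P(x,y)P(x',y')$ and $X_2=P(x,y')P(x',y)$. Then
\begin{equation}\label{eq:cross}
|X_1-X_2|\le\tanh(\Delta(P)/2)(X_1+X_2)\le2\tau(X_1+X_2).
\end{equation}

(a) Let $p_1$ and $p_2$ be the marginals of $P$. Summing \eqref{eq:cross} over $x'$ and $y'$ gives
\[
|P(x,y)-p_1(x)p_2(y)|\le2\tau\big(P(x,y)+p_1(x)p_2(y)\big).
\]
Now sum over $x$ and $y$.

(b) The quantity $\log(X_1/X_2)$ is a signed sum of four terms $\log P(x,y)-\log(p_1(x)p_2(y))$. Both arguments of the logarithm are at least $\beta^2$, so each term is at most $\beta^{-2}|P(x,y)-p_1(x)p_2(y)|$ in size. Use $\tau\le\Delta(P)/4$.

(c) Let $\tilde P$ be $P$ with its columns normalized to sum to one. Summing \eqref{eq:cross} for $\tilde P$ over $x$ and $x'$ shows that any two of its columns are within $4\tau$ in $\ell_1$. So $\tilde P$ multiplies the $\ell_1$ distance between probability vectors by at most $2\tau$. We have $Pm/|Pm|_1=\tilde P\tilde m$, where $\tilde m$ is $m$ reweighted by the column sums of $P$ and normalized. The column sums are within a factor $\kappa$ of each other, so $|\tilde m-\tilde m'|_1\le2\kappa|m-m'|_1$.
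\end{proof}

\end{document}
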